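\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb,amsthm}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Proposition}[theorem]{Proposition}
\newtheorem{Conjecture}[theorem]{Conjecture}
\newtheorem{Corollary}[theorem]{Corollary}

\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Oc}{\mathcal{O}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fp}{\mathfrak{p}}

\title[Low-energy decompositions]{Low-energy decompositions over the integers and the complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that every finite set $A$ of integers has a partition $A=B\cup C$ whose $s$-fold additive and multiplicative energies satisfy
\[ E_s(B)\ll_s |B|^{2s-c\log s} \quad\text{and}\quad M_s(C)\le |C|^{2s-c\log s}, \]
where $c>0$ is absolute. The best saving previously known, both here and in the weaker problem of Bourgain--Chang on sumsets and product sets, had order $\log s/\log\log s$. For arbitrary finite sets of complex numbers we obtain the saving $c\log s/\log\log s$, which is optimal by a construction of Bloom, Sawin, Schildkraut and Zhelezov. Thus, for large $s$, the integers obey a strictly stronger sum-product estimate than the reals.
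\end{abstract}

\maketitle

\section{Introduction}

The sum-product phenomenon asserts that a finite set of numbers cannot be highly structured under both addition and multiplication. Our subject is the strength of this principle when the number of summands and factors is large. For a natural number $s$ and a finite set $A\subseteq\mathbb{C}$, put
\[ sA=\{a_1+\dots+a_s \mid a_i\in A\} \quad\text{and}\quad A^{(s)}=\{a_1\cdots a_s \mid a_i\in A\}. \]
The central problem goes back to Erd\H{o}s and Szemer\'edi \cite{ES}.

\begin{Conjecture}\label{conj}
For all $s\ge2$ and $\epsilon>0$, every finite set $A\subseteq\mathbb{Z}$ satisfies
\[ |sA|+|A^{(s)}|\gg_{s,\epsilon}|A|^{s-\epsilon}. \]
\end{Conjecture}

Bourgain and Chang \cite{BC04} were the first to prove a bound
\begin{equation}\label{sp}
|sA|+|A^{(s)}|\gg_s |A|^{b_s}
\end{equation}
with $b_s\to\infty$, and they later extended this to number fields \cite{BC09}. The record for integers, $b_s\gg\log s/\log\log s$, is due to P\'alv\"olgyi and Zhelezov \cite{PZ}.

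A stronger form of the problem was introduced by Balog and Wooley \cite{BW}. Let $E_s(A)$ and $M_s(A)$ count the solutions in $A^{2s}$ of
\[ a_1+\dots+a_s=a_{s+1}+\dots+a_{2s} \quad\text{and}\quad a_1\cdots a_s=a_{s+1}\cdots a_{2s} \]
respectively. Both energies can be large, as the union of an arithmetic and a geometric progression shows, and so one allows $A$ to be split. Given an infinite set $\mathcal{Z}\subseteq\mathbb{C}$, let $\eta_s(\mathcal{Z})$ be the supremum of those $\eta$ for which every finite $A\subseteq\mathcal{Z}$ has a partition $A=B\cup C$ with
\begin{equation}\label{led}
E_s(B)\ll_{s,\eta,\mathcal{Z}}|B|^{2s-\eta} \quad\text{and}\quad M_s(C)\ll_{s,\eta,\mathcal{Z}}|C|^{2s-\eta}.
\end{equation}
One of the two parts contains half of $A$, and the Cauchy--Schwarz inequality gives
\begin{equation}\label{cs}
|B|^{2s}\le E_s(B)|sB| \quad\text{and}\quad |C|^{2s}\le M_s(C)|C^{(s)}|.
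\end{equation}
Hence \eqref{led} implies \eqref{sp} with $b_s=\eta$.

Mudgal \cite[Theorem 1.2 and Corollary 1.3]{Mu21} proved that $\eta_s(\mathbb{Z})\ge(\log\log s)^{1/2-o(1)}$. Shkredov \cite{Sh} raised this to $(\log s)^{1/2-o(1)}$, and Mudgal \cite{Mu23} then obtained $\eta_s(\mathbb{Q})\gg\log s/\log\log s$. As is discussed in \cite{Mu23}, the examples in \cite[Proposition 1.5]{PZ} had suggested that this was the limit of the method. Our first theorem goes past it.

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $s\ge2$ be an integer and let $F\subseteq\mathbb{C}$ be a number field of degree $d$. Then every finite set $A\subseteq F$ has a partition $A=B\cup C$ such that
\[ E_s(B)\ll_{s,d}|B|^{2s-c\log s} \quad\text{and}\quad M_s(C)\le|C|^{2s-c\log s}. \]
\end{theorem}

By \eqref{cs}, this also improves the bound of P\'alv\"olgyi and Zhelezov.

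\begin{Corollary}\label{cormain}
There is an absolute constant $c>0$ such that, for every $s\ge2$ and every finite set $A\subseteq\mathbb{Z}$,
\[ |sA|+|A^{(s)}|\gg_s|A|^{c\log s}. \]
\end{Corollary}

The corresponding statement for real numbers is false. Bloom, Sawin, Schildkraut and Zhelezov \cite[Theorem 1.4]{BSSZ} have constructed, for each $s\ge3$, arbitrarily large sets $A\subseteq\mathbb{R}$ with
\begin{equation}\label{bssz}
\max\{|sA|,|A^{(s)}|\}\le|A|^{O(\log s/\log\log s)}.
\end{equation}
They suggest that this exponent is the truth. The known lower bound for real sets is $b_s\gg(\log s)^c$ for some $c>0$. It comes from work of Mudgal \cite{Mu24} and of Gowers, Green, Manners and Tao \cite{GGMT}; see \cite[\S1.1]{BSSZ}, and see \cite{Mu26} for a remark on decompositions. We close this gap by means of the following asymmetric result.

\begin{theorem}\label{complex}
There is an absolute constant $D\ge2$ with the following property. Let $k\ge1$ and $0<\epsilon\le1$, and let $s,t\ge2$ be integers with $s\ge t^{Dk/\epsilon}$. Then every finite set $A\subseteq\mathbb{C}$ has a partition $A=B\cup C$ such that
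\[ E_t(B)\ll_s|B|^{t+\epsilon t} \quad\text{and}\quad M_s(C)\le|C|^{2s-k}. \]
\end{theorem}

For comparison, \cite[Theorem 1.2]{Mu21} treats sets of integers with $\epsilon=3/5$, and takes $s$ doubly exponential in $kt\log t$. The dependence of $s$ on $k$ and $t$ in Theorem \ref{complex} has the correct shape, as we explain in \S2.

\begin{Corollary}\label{corcomplex}
For all sufficiently large $s$,
\[ \frac{\log s}{\log\log s}\ll\eta_s(\mathbb{C})\le\eta_s(\mathbb{R})\ll\frac{\log s}{\log\log s}. \]
In particular, \eqref{sp} holds for all finite $A\subseteq\mathbb{C}$ with $b_s\gg\log s/\log\log s$, and this is optimal up to the constant.
\end{Corollary}

The order of growth is thereby determined over $\mathbb{R}$ and $\mathbb{C}$. Over $\mathbb{Z}$ it is not. The known upper bound is $\eta_s(\mathbb{Z})\le(2s+1)/3$, from \cite{BW}, and we do not reach the estimate $\eta_s(\mathbb{Z})\gg s$ that one would like to have. Proposition \ref{barrier} isolates a problem about divisors which any further improvement in order must solve.

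The paper is arranged as follows. In \S2 we state the two arithmetic estimates behind our theorems and discuss their sharpness. The results that we quote are collected in \S3, and the partition is constructed in \S4. Theorems \ref{main} and \ref{complex} are deduced in \S5 and \S6, and the two arithmetic estimates are proved in \S7 and \S8.

\textbf{Notation.} Logarithms are natural unless a base is shown. Constants implied by $\ll$, $\gg$ and $O(\cdot)$ are absolute, apart from any dependence displayed in a subscript. The parts of a partition may be empty. The rank of a finitely generated abelian group is its torsion-free rank. For a number field $F$, we write $\Oc$ for its ring of integers and $v_\fp$ for the valuation at a prime ideal $\fp$.

\section{Further applications and discussion}

Our first estimate bounds the additive energy inside a multiplicative group.

\begin{Proposition}\label{energy}
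Let $t\ge2$ be an integer, and let $\Gamma\le\mathbb{C}^\times$ be finitely generated of rank at most $r$. Then every finite subset $A$ of a coset of $\Gamma$ satisfies
\[ E_t(A)\ll_t t^{O(tr)}|A|^t. \]
\end{Proposition}

The usual route to such bounds, as in \cite{Ch09,Mu24}, is through the quantitative subspace theorem. With the estimates of Amoroso and Viada \cite{AV}, it gives $\exp(t^{O(1)}r)$ in place of $t^{O(tr)}$. Our proof does not use the subspace theorem.

The factor $t^{O(tr)}$ is best possible. Indeed, let $t$ be large. For infinitely many $d$, the proof of \cite[Lemma 4.2]{BSSZ} with $Y=t$ supplies a set $A$ of units in a totally real field of degree $d$ such that
\[ |A|\ge(c_1t)^d,\qquad |tA|\le(te^t/c_1)^d,\qquad |A^{(s)}|\le(st/c_1)^d\quad(s\ge2), \]
with $c_1>0$ absolute. The unit group has rank $d-1$, and \eqref{cs} gives $E_t(A)\ge t^{td/2}|A|^t$. These sets also satisfy $|tA|\le|A|^{t/4}$, and $|A^{(s)}|\le|A|^{O(\log s/\log t)}$ when $s\ge t$. By \eqref{cs} again, the conclusion of Theorem \ref{complex} with $\epsilon=1/2$ can hold for $s\ge t$ only if $k\ll\log s/\log t$.

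Suppose now that $|U+U|\le K|U|$. Applying \eqref{cs} and the Pl\"unnecke--Ruzsa inequality to $A=U\cap x\Gamma$, we see from Proposition \ref{energy} that
\begin{equation}\label{weak}
|U\cap x\Gamma|\ll_t t^{O(r)}K|U|^{1/t}\qquad(x\in\mathbb{C}^\times,\ t\ge2).
\end{equation}
The growth of the base $t^{O(1)}$ with $t$ is what produces the denominator $\log\log s$. In a field of bounded degree, the base can be taken to be an absolute constant.

\begin{Proposition}\label{inter}
Let $F$ be a number field of degree $d$, let $\Gamma\le F^\times$ be finitely generated of rank at most $r$, and let $x\in F^\times$. Suppose that $U\subseteq F$ is finite and non-empty, with $|U+U|\le K|U|$. Then, for every $\epsilon>0$,
\[ |U\cap x\Gamma|\ll_{d,\epsilon}e^{2r}K^{O(1)}|U|^{\epsilon}. \]
\end{Proposition}

When $U=\{1,\dots,N\}$ and $\Gamma$ is generated by primes, a bound of this kind follows from Rankin's trick for smooth numbers. To prove it in general, we take random elements $X\in U\cap x\Gamma$ and $Y\in U$, and try to read the valuations of $X$ from $X+Y$ by predicting the $\fp$-adic digits of $Y$. Digit prediction is used for a similar purpose by Zhang, Zeng and Wang \cite[\S2 and \S4]{ZZW}, with an entropy cost of order $\log\log|U|$ for each prime. We cannot afford this, since our $r$ is comparable with $\log|U\cap x\Gamma|$. The new point is that, in large residue characteristic, a digit which is hard to predict must either carry a great deal of entropy or contribute to the doubling of $U$. In a field of bounded degree, only boundedly many primes have small residue characteristic.

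We finish this section with the obstacle to going beyond $\log s$.

\begin{Proposition}\label{barrier}
Fix $L\in\mathbb{N}$ and $\kappa>0$. Suppose that for infinitely many $n$ there are a product $Q$ of $n$ distinct primes and a set $A$ of at least $e^{\kappa n}$ positive divisors of $Q$, such that $A$ meets at most $L$ residue classes modulo each prime factor of $Q$. Then $\eta_s(\mathbb{Z})\le\kappa^{-1}L\log(s+1)$ for all $s\ge2$.
\end{Proposition}

\begin{proof}
Considering exponents gives $|A^{(s)}|\le(s+1)^n$. Modulo a prime factor of $Q$, a sum of $s$ elements of $A$ is determined by the number of summands in each class. Hence $sA$ meets at most $(s+1)^{Ln}$ classes modulo $Q$. Since $sA\subseteq[1,sQ]$, we get $|sA|\le s(s+1)^{Ln}$. The claim follows from \eqref{cs}.
\end{proof}

Such sets would contradict Conjecture \ref{conj}, and we do not expect them to exist, but we have been unable to rule them out.

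\section{Preliminaries}

For finite sets $A_1,\dots,A_{2t}\subseteq\mathbb{C}$, let $E_t(A_1,\dots,A_{2t})$ count the solutions of
\begin{equation}\label{eqn}
a_1+\dots+a_t=a_{t+1}+\dots+a_{2t}
\end{equation}
with $a_i\in A_i$. The following facts are standard; compare \cite[\S3]{Mu21}.

\begin{lemma}\label{holder}
For finite subsets of $\mathbb{C}$ and integers $s\ge t\ge1$, we have
\begin{align*}
E_t(A_1,\dots,A_{2t})&\le\prod_{i=1}^{2t}E_t(A_i)^{1/2t},\\
E_t(A_1\cup\dots\cup A_n)^{1/2t}&\le\sum_{i=1}^nE_t(A_i)^{1/2t},\\
E_s(A)&\le|A|^{2s-2t}E_t(A).
\end{align*}
\end{lemma}

\begin{proof}
The sets involved generate an additive group isomorphic to some $\mathbb{Z}^m$, and $E_t(A)=\|\widehat{1_A}\|_{2t}^{2t}$ on its dual torus. The first two claims follow from the inequalities of H\"older and Minkowski, and the third from $|\widehat{1_A}|\le|A|$.
\end{proof}

Next we record the Pl\"unnecke--Ruzsa inequality \cite[Corollary 6.29]{TV}, the Balog--Szemer\'edi--Gowers theorem \cite[\S2.5]{TV}, and the weak polynomial Freiman--Ruzsa theorem over $\mathbb{Z}$ \cite[Theorem 1.3]{GGMT}.

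\begin{lemma}\label{tools}
Let $W$ be a finite, non-empty subset of an abelian group $G$.
\begin{enumerate}
\item[(i)] If $|W+W|\le K|W|$, then $|tW|\le K^t|W|$ for all $t\in\mathbb{N}$.
\item[(ii)] If $K\ge2$ and $E_2(W)\ge|W|^3/K$, then some $W'\subseteq W$ satisfies $|W'|\ge K^{-O(1)}|W|$ and $|W'+W'|\le K^{O(1)}|W'|$.
\item[(iii)] If $G=\mathbb{Z}^m$, $K\ge2$ and $|W+W|\le K|W|$, then some $W'\subseteq W$ with $|W'|\ge K^{-O(1)}|W|$ lies in a coset of a subgroup of rank $O(\log K)$.
\end{enumerate}
\end{lemma}

The next two lemmas select a small number of places which control a group of given rank.

\begin{lemma}\label{primes}
Let $F$ be a number field and let $\Gamma\le F^\times$ be finitely generated of rank at most $r$. There are distinct prime ideals $\fp_1,\dots,\fp_m$, with $m\le r$, such that every $\gamma\in\Gamma$ with $v_{\fp_1}(\gamma)=\dots=v_{\fp_m}(\gamma)=0$ lies in $\Oc^\times$.
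\end{lemma}

\begin{proof}
The valuations span a subspace of $\operatorname{Hom}(\Gamma,\mathbb{Q})$, and this has dimension at most $r$. Choose a basis from among them.
\end{proof}

\begin{lemma}\label{sparse}
Let $V\le\mathbb{R}^d$ be a subspace containing $(1,\dots,1)$. There is a set $\Sigma\subseteq\{1,\dots,d\}$ with $|\Sigma|\le4\dim V$ such that
\[ \frac1d\sum_{j=1}^d|u_j|\le3\max_{j\in\Sigma}|u_j|\qquad(u\in V). \]
\end{lemma}

\begin{proof}
Batson, Spielman and Srivastava \cite[Theorem 3.1]{BSS} proved the following. If vectors $v_j\in\mathbb{R}^n$ satisfy $\sum_jv_jv_j^T=I$, then there are weights $w_j\ge0$, at most $4n$ of them non-zero, with $I\preceq\sum_jw_jv_jv_j^T\preceq9I$. Applied to the orthogonal projections of the standard basis vectors onto $V$, this gives
\[ \sum_ju_j^2\le\sum_jw_ju_j^2\le9\sum_ju_j^2\qquad(u\in V). \]
The choice $u=(1,\dots,1)$ shows that $\sum_jw_j\le9d$. Let $\Sigma$ be the support of $w$. Then $d^{-1}\sum_ju_j^2\le9\max_{j\in\Sigma}u_j^2$, and we conclude by Cauchy--Schwarz.
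\end{proof}

Finally, we need some facts about the Shannon entropy $H$. All our random variables have finite range. For random variables $Z,Z'$ in an abelian group, taken to be independent, the Ruzsa distance is
\[ \dist(Z,Z')=H(Z-Z')-\tfrac12H(Z)-\tfrac12H(Z'). \]
It is unchanged by translating either variable, and it is at least $\frac12|H(Z)-H(Z')|$. The following are results of Green, Manners and Tao \cite[Propositions 1.3 and 1.4]{GMT}.

\begin{lemma}\label{gmt}
Let $Z,Z'$ be random variables in an abelian group $G$.
\begin{enumerate}
\item[(i)] There is an absolute constant $\epsilon_0>0$ such that, if $\dist(Z,Z')\le\epsilon_0$, then the uniform variable $Z_L$ on some finite subgroup $L\le G$ satisfies $\dist(Z,Z_L)\le12\dist(Z,Z')$.
\item[(ii)] If $\pi$ is a homomorphism on $G$, then
\[ \dist(Z,Z')\ge\dist(\pi Z,\pi Z')+\mathbb{E}_{y,y'}\dist\big((Z\mid\pi Z=y),(Z'\mid\pi Z'=y')\big), \]
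where $y$ and $y'$ are independent and distributed as $\pi Z$ and $\pi Z'$.
\end{enumerate}
\end{lemma}

\section{Set up for the decomposition}

We first pass from a large $s$-fold energy to a set of small doubling. Inverse theorems of this type appear in \cite{Mu21,Sh,Mu23}, and we give a short proof of the version that we need. Here $E_s$ is defined using the group law, so that the lemma applies to $M_s$ when $G=F^\times$.

\begin{lemma}\label{inverse}
Let $s\ge2$ and $k>0$, and let $A$ be a finite, non-empty subset of an abelian group $G$ with $E_s(A)\ge|A|^{2s-k}$. Let $R\ge\max\{2,|A|^{k/\log s}\}$. Then there is a finite set $U\subseteq G$ such that
\[ |U|\le R^{O(1)}|A|^k,\qquad|U+U|\le R^{O(1)}|U|,\qquad|A\cap U|\ge R^{-O(1)}|A|. \]
\end{lemma}

\begin{proof}
Let $\mu$ be the uniform probability measure on $A$, and let $\mu_j$ be its $j$-fold convolution, with $\mu_0$ the point mass at $0$. The numbers $\alpha_j=\|\mu_j\|_2^2=E_j(A)|A|^{-2j}$ are non-increasing, by Young's inequality. Put $m=\lfloor\log_2s\rfloor\ge\frac12\log s$. Then
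\[ 1\ge\alpha_1\ge\alpha_{2^m}\ge\alpha_s\ge|A|^{-k}\ge R^{-2m}, \]
and so $\alpha_{2j}\ge R^{-2}\alpha_j$ for some $j\in\{1,2,4,\dots,2^{m-1}\}$. Write $f=\mu_j$, $\alpha=\alpha_j$ and $T=64R^2$.

Decompose $f=f_1+f_2+f_3$, where $f_1$ is the part on which $f>T\alpha$ and $f_3$ is the part on which $f<\alpha/T$. Then $\|f_1\|_1\le1/T$ and $\|f_3\|_2^2\le\alpha/T$. Since $f*f\le f_2*f_2+2f_1*f+2f_3*f$ pointwise, Young's inequality gives
\[ \|f_2*f_2\|_2\ge\frac{\sqrt\alpha}{R}-4\sqrt{\frac\alpha T}=\frac{\sqrt\alpha}{2R}\ge\sqrt{\frac\alpha T}. \]
The support $W$ of $f_2$ has $|W|\le T/\alpha$, and $f_2\le T\alpha$. Therefore
\[ |W|^3\ge E_2(W)\ge T^{-5}\alpha^{-3}\ge T^{-8}|W|^3. \]
By Lemma \ref{tools}(ii), there is $W'\subseteq W$ with $|W'|\ge R^{-O(1)}/\alpha$ and $|W'+W'|\le R^{O(1)}|W'|$. As $f\ge\alpha/T$ on $W$, we have
\[ \sum_x\mu_{j-1}(x)\mu(W'-x)=\sum_{w\in W'}f(w)\ge R^{-O(1)}. \]
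Some translate $U=W'-x$ thus has $\mu(U)\ge R^{-O(1)}$. Moreover $|U|\le T/\alpha\le T|A|^k$.
\end{proof}

\begin{lemma}\label{cover}
Let $F$ be a field, let $K\ge2$, and let $V\subseteq F^\times$ be finite and non-empty with $|V^{(2)}|\le K|V|$. Then $V$ is covered by $K^{O(1)}$ cosets of a finitely generated group $\Gamma\le F^\times$ of rank $O(\log K)$.
\end{lemma}

\begin{proof}
Let $\pi$ map the group generated by $V$ onto its torsion-free quotient $\mathbb{Z}^m$. Put $W=\pi(V)$, and let $V_0$ be a largest fibre of $\pi$ in $V$. By Lemma \ref{tools}(i),
\[ |W+W||V_0|\le|V^{(3)}|\le K^3|V|\le K^3|W||V_0|. \]
Lemma \ref{tools}(iii) now yields $W'\subseteq W$, of size at least $K^{-O(1)}|W|$, inside a coset of a group $L\le\mathbb{Z}^m$ of rank $O(\log K)$. If $W$ meets $n$ cosets of $L$, then $n|W'|\le|W+W'|\le K^3|W|$. Hence $n\le K^{O(1)}$, and we may take $\Gamma=\pi^{-1}(L)$.
\end{proof}

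The partition is now built by the greedy procedure of Balog and Wooley \cite{BW}.

\begin{lemma}\label{partition}
Let $F\subseteq\mathbb{C}$ be a field, let $s\ge2$ and $1\le k\le s$, and let $A\subseteq F^\times$ have $N$ elements, where $N$ is sufficiently large in terms of $s$. Put $R=N^{k/\log s}$. There is a partition $A=B\cup C$ with $M_s(C)\le|C|^{2s-k}$ such that either $B$ is empty, or both of the following hold.
\begin{enumerate}
\item[(i)] We have $|B|\ge R^{-O(1)}N$.
\item[(ii)] The set $B$ is a disjoint union of at most $R^{O(1)}$ sets, each lying in a coset of a finitely generated subgroup of $F^\times$ of rank $O(\log R)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $k\ge1$ and $N$ is large, we have $R\ge\max\{2,\log N\}$. Put $A_0=A$. Suppose that $A_i$ has been defined and that $M_s(A_i)>|A_i|^{2s-k}$. Apply Lemma \ref{inverse} in the group $F^\times$, then Lemma \ref{cover}, and then the pigeonhole principle. We obtain $B_i\subseteq A_i$, inside one coset of a group of rank $O(\log R)$, with $|B_i|\ge R^{-D_0}|A_i|$ for an absolute constant $D_0$. Put $A_{i+1}=A_i\setminus B_i$.

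As $|A_i|\le N\exp(-iR^{-D_0})$, the process stops after at most $1+R^{D_0}\log N\le R^{O(1)}$ steps. Let $C$ be the final set $A_i$, and let $B$ be the union of the sets removed. If $B$ is non-empty then it contains $B_0$, which gives (i).
\end{proof}

Two reductions will be used in both of the following sections. Sets of bounded size may be placed wholly in $B$, by enlarging the implied constant. Also, we may assume that $0\notin A$, because Lemma \ref{holder} gives $E_t(B\cup\{0\})\le4^t\max\{E_t(B),1\}$.

\section{Proof of Theorem \ref{main}}

Let $c>0$ be a small absolute constant, and put $k=c\log s$. If $k\le1$, we take $B=A$ and use the trivial bound $E_s(A)\le|A|^{2s-1}$. We therefore assume that $k>1$, that $A\subseteq F^\times$, and that $N=|A|$ is large in terms of $s$ and $d$. Let $A=B\cup C$ be the partition from Lemma \ref{partition}, so that $R=N^c$. It suffices to prove that $E_s(B)\le|B|^{2s-k}$.

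Suppose otherwise. Then $B$ is non-empty, and Lemma \ref{inverse}, applied in the additive group of $F$, gives a set $U$ with
\[ |U|\le R^{O(1)}N^k,\qquad|U+U|\le R^{O(1)}|U|,\qquad|B\cap U|\ge R^{-O(1)}|B|. \]
By parts (i) and (ii) of Lemma \ref{partition}, there is a coset $x\Gamma$ of a group of rank $O(\log R)$ for which
\[ |U\cap x\Gamma|\ge R^{-O(1)}N. \]
On the other hand, Proposition \ref{inter} with $\epsilon=1/(2k)$ gives
\[ |U\cap x\Gamma|\ll_{s,d}R^{O(1)}N^{1/2}. \]
Both exponents of $R$ are absolute, and so $N^{1/2}\ll_{s,d}N^{O(c)}$. If $c$ is small enough, this is impossible for large $N$. The proof is complete. \qed

\section{Proof of Theorem \ref{complex}}

The hypothesis $s\ge t^{Dk/\epsilon}$ ensures that $k,t\le s$. Assume that $A\subseteq\mathbb{C}^\times$ and that $N=|A|$ is large in terms of $s$. Apply Lemma \ref{partition} with $F=\mathbb{C}$, noting that
\[ R=N^{k/\log s}\le N^{\epsilon/(D\log t)}. \]
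We may suppose that $B$ is non-empty. Let $B_1,\dots,B_n$ be the sets in part (ii) of that lemma. Lemma \ref{holder} and Proposition \ref{energy} give
\[ E_t(B)^{1/2t}\ll_t t^{O(\log R)}\sum_{i=1}^n|B_i|^{1/2}\le t^{O(\log R)}(n|B|)^{1/2}. \]
Since $n\le R^{O(1)}$, it follows that
\[ E_t(B)^{1/t}\ll_tR^{O(\log t)}|B|\le N^{O(\epsilon/D)}|B|. \]
If $D$ is large enough, then the factor $N^{O(\epsilon/D)}$ is at most $N^{\epsilon/2}$, and part (i) of Lemma \ref{partition} gives $|B|\ge N^{1/2}$. Hence $E_t(B)\ll_t|B|^{t+\epsilon t}$, as required. \qed

\begin{proof}[Proof of Corollary \ref{corcomplex}]
The upper bound follows from \eqref{cs} and \eqref{bssz}. For the lower bound, apply Theorem \ref{complex} with
\[ t=\lceil\log s\rceil,\qquad\epsilon=\frac12,\qquad k=\frac{\log s}{2D\log t}. \]
For large $s$ we have $1\le k\le t/2$, and Lemma \ref{holder} gives
\[ E_s(B)\le|B|^{2s-2t}E_t(B)\ll_s|B|^{2s-t/2}\le|B|^{2s-k}. \]
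Thus $\eta_s(\mathbb{C})\ge k\gg\log s/\log\log s$.
\end{proof}

\section{Proof of Proposition \ref{energy}}

We shall cut $A$ into cells using $O(r+1)$ places, at a cost of $t^{O(1)}$ for each place, so that ratios within a cell are units of very small height. The cutting is done by the following lemma. For $M=0$ it is the argument of Chang \cite[Proposition 8]{Ch03}.

\begin{lemma}\label{decouple}
Let $A\subseteq\mathbb{C}$ be finite and non-empty, let $\nu:A\to\mathbb{Z}$, and let $M\ge0$ be an integer. Suppose that every solution of \eqref{eqn} in $A$ has two indices $i\ne j$ with $|\nu(a_i)-\nu(a_j)|\le M$. Then the sets $A_n=\nu^{-1}(n)$ satisfy
\[ E_t(A)^{1/t}\le2t^2(2M+1)\sum_nE_t(A_n)^{1/t}. \]
\end{lemma}

\begin{proof}
Put $x_n=E_t(A_n)^{1/2t}$. Summing over the pair of indices and over the values of $\nu$ at them, we see from Lemma \ref{holder} that
\[ E_t(A)\le\binom{2t}{2}E_t(A)^{1-1/t}\sum_{|n-n'|\le M}x_nx_{n'}. \]
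The last sum is at most $(2M+1)\sum_nx_n^2$.
\end{proof}

For the cells we use the Frobenius congruence, a classical device for numbers of small height; see Dobrowolski \cite{Do} and Bombieri--Zannier \cite{BZ}. Below, $\sigma$ runs over the $d$ embeddings of $F$ into $\mathbb{C}$. It is essential that the implied constant does not depend on $d$.

\begin{lemma}\label{small}
Let $t\ge2$, let $F\subseteq\mathbb{C}$ be a number field of degree $d$, and let $A\subseteq\Oc^\times$ be a finite set such that
\[ \frac1d\sum_\sigma\big|\log|\sigma(a)|\big|\le\frac1{80t^3}\qquad(a\in A). \]
Then $E_t(A)\ll_t|A|^t$.
\end{lemma}

\begin{proof}
For $n\ge2$ the $n$th prime lies in $[n,n^2]$, so we can fix primes $p_1<\dots<p_t$ in $[4t,25t^2]$. Let $p$ be one of them, let $(a_1,\dots,a_{2t})\in A^{2t}$ solve \eqref{eqn}, and put
\[ \beta=a_1^p+\dots+a_t^p-a_{t+1}^p-\dots-a_{2t}^p. \]
Raising \eqref{eqn} to the power $p$ shows that $\beta\in p\Oc$. If $\beta\neq0$, then its norm is at least $p^d$ in absolute value, and so
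\[ \log p\le\frac1d\sum_\sigma\log|\sigma(\beta)|\le\log(2t)+\frac pd\sum_{i=1}^{2t}\sum_\sigma\big|\log|\sigma(a_i)|\big|\le\log(2t)+\frac58. \]
This contradicts $p\ge4t$. Hence every solution of \eqref{eqn} in $A$ lies on the algebraic set $\mathcal{W}\subseteq\mathbb{C}^{2t}$ defined by
\[ x_1^{p_j}+\dots+x_t^{p_j}=x_{t+1}^{p_j}+\dots+x_{2t}^{p_j}\qquad(1\le j\le t). \]

We claim that $\dim\mathcal{W}\le t$. Let $\mathcal{W}'$ be an irreducible component of dimension at least $t$. Then some $t$ coordinates $x_{i_1},\dots,x_{i_t}$ are algebraically independent on $\mathcal{W}'$. The corresponding minor of the Jacobian matrix of the system is
\[ \pm p_1\cdots p_t\det\big(x_{i_l}^{p_j-1}\big)_{1\le j,l\le t}. \]
This is a non-zero polynomial in those coordinates, and so it is non-zero at some point of $\mathcal{W}'$. Near that point $\mathcal{W}$ is a manifold of dimension $t$, which proves the claim.

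An irreducible variety of dimension $n$ and degree $\Delta$ contains at most $\Delta|A|^n$ points of $A^{2t}$. This follows by induction on $n$, upon fixing a non-constant coordinate and applying B\'ezout's theorem. Since $\mathcal{W}$ depends only on $t$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{energy}]
After a dilation, we may assume that $\Gamma$ is generated by $A$. Consider the $\mathbb{Q}$-algebra generated by the elements of $A$, their inverses, and the inverses of their non-zero differences. Its quotient by a maximal ideal is a number field $F$, by the Nullstellensatz. The quotient map is injective on $A$, sends solutions of \eqref{eqn} to solutions, and sends $\Gamma$ to a subgroup of $F^\times$ of rank at most $r$. We may therefore assume that $\Gamma\le F^\times$, with $F\subseteq\mathbb{C}$ of some degree $d$.

Choose $\fp_1,\dots,\fp_m$ by Lemma \ref{primes}. Let $V\le\mathbb{R}^d$ be spanned by $(1,\dots,1)$ and the vectors $(\log|\sigma(\gamma)|)_\sigma$ with $\gamma\in\Gamma\cap\Oc^\times$. Then $\dim V\le r+1$, and Lemma \ref{sparse} supplies a set $\Sigma$ of at most $4(r+1)$ embeddings. Put $\delta=1/(240t^3)$, and consider the functions
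\[ v_{\fp_i}(a)\quad(1\le i\le m)\qquad\text{and}\qquad\big\lfloor\delta^{-1}\log|\sigma(a)|\big\rfloor\quad(\sigma\in\Sigma). \]
In any solution of \eqref{eqn}, the least value of $v_{\fp_i}$ is attained twice, and the two largest values of $|\sigma(\cdot)|$ are within a factor $2t$ of each other. Each of our functions thus meets the hypothesis of Lemma \ref{decouple}, on every subset of $A$, with $M=\lceil\delta^{-1}\log(2t)\rceil\le t^{O(1)}$. Applying that lemma once for each function, we find that
\[ E_t(A)^{1/t}\le t^{O(r+1)}\sum_{A'}E_t(A')^{1/t}, \]
where $A'$ runs over the non-empty joint level sets of the functions.

Fix such a cell $A'$ and an element $a_0\in A'$. Every $\gamma\in a_0^{-1}A'$ lies in $\Gamma\cap\Oc^\times$, by the choice of the $\fp_i$, and satisfies $|\log|\sigma(\gamma)||<\delta$ for $\sigma\in\Sigma$. By the choice of $\Sigma$, the average of $|\log|\sigma(\gamma)||$ over all $\sigma$ is at most $3\delta=1/(80t^3)$. Lemma \ref{small} now gives $E_t(A')^{1/t}\ll_t|A'|$. Summing over the cells, we obtain $E_t(A)^{1/t}\ll_tt^{O(r)}|A|$.
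\end{proof}

\section{Proof of Proposition \ref{inter}}

For a random variable $Z$, let
\[ \rho(Z)=1-\max_z\mathbb{P}(Z=z) \]
be the probability that the best guess at its value is wrong. The following lemma is where the residue characteristic enters.

\begin{lemma}\label{local}
Let $p$ be a prime and let $Z,Z'$ be random variables in a vector space over $\mathbb{F}_p$. Then
\[ \rho(Z)\le H(Z)\quad\text{and}\quad\rho(Z)\ll\dist(Z,Z')+\frac{H(Z)}{\log p}. \]
\end{lemma}

\begin{proof}
The first bound holds because $H(Z)\ge-\log\max_z\mathbb{P}(Z=z)\ge\rho(Z)$. For the second, write $\lambda=\dist(Z,Z')$. As $\rho(Z)\le1$, we may assume that $\lambda\le\epsilon_0$. Lemma \ref{gmt}(i) then gives a finite subgroup $L$ with $\big|H(Z)-\log|L|\big|\le24\lambda$. If $L$ is trivial, then $\rho(Z)\le H(Z)\le24\lambda$. Otherwise $|L|\ge p$, and so $\rho(Z)\le1\le(H(Z)+24\lambda)/\log p$.
\end{proof}

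Next we bound the uncertainty that remains in a valuation of $X$ once $X+Y$ is known. The prediction rule is that of \cite[Lemma 2.3]{ZZW}.

\begin{lemma}\label{decode}
Let $G_0\supseteq G_1\supseteq\cdots$ be subgroups of an abelian group $G$. Let $X$ and $Y$ be independent random variables in $G$, with $X$ taking values in $G_0\setminus\bigcap_nG_n$. Let $\xi$ be the largest $n$ for which $X\in G_n$, and put
\[ \rho_n=\sum_{y\in G/G_n}\mathbb{P}(Y\in y)\,\rho\big(Y\bmod G_{n+1}\mid Y\in y\big). \]
Then, for every $0<\theta\le1$,
\[ H(\xi\mid X+Y)\le2+\log(1/\theta)+2\theta\,\mathbb{E}\sum_{0\le n<\xi}\rho_n. \]
\end{lemma}

\begin{proof}
Inside each coset of $G_n$, mark a coset of $G_{n+1}$ that is most likely to contain $Y$, breaking ties arbitrarily. Put $\chi_n(z)=0$ if $z+G_{n+1}$ is marked, and $\chi_n(z)=1$ if not. Thus $\mathbb{E}\chi_n(Y)=\rho_n$.

Write $S=X+Y$. If $n<\xi$, then $S$ and $Y$ agree modulo $G_{n+1}$. If $n=\xi$, they agree modulo $G_n$ but not modulo $G_{n+1}$. Hence
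\begin{equation}\label{errors}
\chi_n(S)=\chi_n(Y)\quad(n<\xi)\qquad\text{and}\qquad\chi_\xi(S)+\chi_\xi(Y)\ge1.
\end{equation}

For $z\in G$ and $n\ge0$, define
\begin{gather*}
w_n(z)=\chi_n(z)+\rho_n,\qquad W_n(z)=\sum_{0\le j<n}w_j(z),\\
q(n\mid z)=e^{-\theta W_n(z)}-e^{-\theta W_{n+1}(z)}.
\end{gather*}
The numbers $q(n\mid z)$ are non-negative, and their sum over $n$ is at most $1$. Since $0\le w_n\le2$, and $1-e^{-u}\ge u/3$ for $0\le u\le2$, we have $q(n\mid z)\ge\frac13\theta w_n(z)e^{-\theta W_n(z)}$. Gibbs' inequality therefore gives
\[ H(\xi\mid S)\le\mathbb{E}\log\frac1{q(\xi\mid S)}\le\log\frac3\theta+\theta\,\mathbb{E}W_\xi(S)+\mathbb{E}\log\frac1{w_\xi(S)}. \]

Now condition on a value of $X$. This fixes $\xi=n$ and leaves the law of $Y$ unchanged. By \eqref{errors}, the expectation of $W_n(S)$ is $2\sum_{j<n}\rho_j$. Moreover, $w_n(S)\ge1$ unless $\chi_n(S)=0$. In that event $w_n(S)=\rho_n$, and \eqref{errors} forces $\chi_n(Y)=1$, so the event has probability at most $\rho_n$. The expectation of $\log(1/w_n(S))$ is thus at most $\rho_n\log(1/\rho_n)\le1/e$, where we read this as $0$ if $\rho_n=0$. As $\log3+1/e<2$, averaging over $X$ proves the lemma.
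\end{proof}

\begin{proof}[Proof of Proposition \ref{inter}]
We may assume that $0<\epsilon\le1/2$, and it is enough to prove the bound with $|U|^{O(\epsilon)}$ in place of $|U|^\epsilon$. Multiplying $U$ and $x$ by a positive integer, we may also assume that $U\subseteq\Oc$. Suppose that $A=U\cap x\Gamma$ is non-empty. Let $X$ and $Y$ be independent and uniformly distributed on $A$ and $U$ respectively, and put $S=X+Y$. Choose $\fp_1,\dots,\fp_m$ by Lemma \ref{primes}, and write
\[ \xi_i=v_{\fp_i}(X)\ge0,\qquad\xi=(\xi_1,\dots,\xi_m). \]

Once $\xi$ is known, $X$ is confined to a coset of $\Oc^\times$, a finitely generated group of rank less than $d$. Hence \eqref{weak}, with $t=\lceil1/\epsilon\rceil$, gives
\[ H(X\mid\xi)\le\log K+\epsilon\log|U|+O_{d,\epsilon}(1). \]
Next, $\xi$ is a function of $X$, and $S$ lies in $U+U$. Therefore
\[ H(\xi)-H(\xi\mid S)\le H(X)-H(X\mid S)=H(S)-H(Y)\le\log K. \]
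Adding these inequalities, we obtain
\begin{equation}\label{reduce}
\log|A|\le H(\xi\mid S)+2\log K+\epsilon\log|U|+O_{d,\epsilon}(1).
\end{equation}

To estimate $H(\xi\mid S)$, we define for each non-zero ideal $\fa\subseteq\Oc$ the quantities
\[ h(\fa)=H(Y\bmod\fa)\quad\text{and}\quad g(\fa)=\dist(Y\bmod\fa,-Y\bmod\fa). \]
Both vanish at $\fa=\Oc$. By Lemma \ref{gmt}(ii), we have
\begin{equation}\label{total}
h(\fa)\le\log|U|\quad\text{and}\quad g(\fa)\le\dist(Y,-Y)\le\log K.
\end{equation}

Let $\fp$ be a prime ideal above the rational prime $p$. For a coset $y$ of $\fa$, let $Z_y$ denote $Y\bmod\fa\fp$ conditioned on $Y\in y$. Let $y$ and $y'$ be independent and distributed as $Y\bmod\fa$. The chain rule, and Lemma \ref{gmt}(ii) for the map $\Oc/\fa\fp\to\Oc/\fa$, give
\[ \mathbb{E}_yH(Z_y)=h(\fa\fp)-h(\fa)\quad\text{and}\quad\mathbb{E}_{y,y'}\dist(Z_y,-Z_{y'})\le g(\fa\fp)-g(\fa). \]
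In particular, both increments are non-negative. After translation, $Z_y$ and $-Z_{y'}$ take values in $\fa/\fa\fp$, which is a vector space over $\mathbb{F}_p$. Averaging Lemma \ref{local}, we deduce that
\begin{align}
\mathbb{E}_y\rho(Z_y)&\le h(\fa\fp)-h(\fa),\label{one}\\
\mathbb{E}_y\rho(Z_y)&\ll g(\fa\fp)-g(\fa)+\frac{h(\fa\fp)-h(\fa)}{\log p}.\label{two}
\end{align}

Consider the random ideals $\fa_0=\Oc$ and $\fa_i=\fp_1^{\xi_1}\cdots\fp_i^{\xi_i}$, and put
\[ h_i=h(\fa_i)-h(\fa_{i-1})\ge0,\qquad g_i=g(\fa_i)-g(\fa_{i-1})\ge0. \]
Fix $i$, and condition on the values of $\xi_1,\dots,\xi_{i-1}$. This fixes $\fa_{i-1}$, while $Y$ keeps its law and remains independent of $X$. We may apply Lemma \ref{decode} with $G_n=\fa_{i-1}\fp_i^n$, because $\xi_i$ is the largest $n$ for which $X\in G_n$. The number $\rho_n$ in that lemma is the left side of \eqref{one} and \eqref{two} for $\fa=G_n$ and $\fp=\fp_i$. Writing $p_i$ for the rational prime below $\fp_i$, and telescoping, we get
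\[ \sum_{n<\xi_i}\rho_n\le h_i\quad\text{and}\quad\sum_{n<\xi_i}\rho_n\ll g_i+\frac{h_i}{\log p_i}. \]

If $p_i<e^{1/\epsilon}$, we use the first of these bounds with $\theta=\epsilon$. Otherwise we use the second with $\theta=1$. In either case, averaging over $\xi_1,\dots,\xi_{i-1}$ gives
\[ H(\xi_i\mid S,\xi_1,\dots,\xi_{i-1})\le2+1_{\{p_i<e^{1/\epsilon}\}}\log(1/\epsilon)+O\big(\mathbb{E}g_i+\epsilon\,\mathbb{E}h_i\big). \]
At most $de^{1/\epsilon}$ prime ideals lie above rational primes less than $e^{1/\epsilon}$. Furthermore, \eqref{total} shows that $\sum_ig_i\le\log K$ and $\sum_ih_i\le\log|U|$ for every value of $\xi$. Summing over $1\le i\le m\le r$ and using the chain rule, we conclude that
\[ H(\xi\mid S)\le2r+de^{1/\epsilon}\log(1/\epsilon)+O(\log K+\epsilon\log|U|). \]
Together with \eqref{reduce}, this gives $|A|\ll_{d,\epsilon}e^{2r}K^{O(1)}|U|^{O(\epsilon)}$, as required.
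\end{proof}

\end{document}
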